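\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bFp}{\bar{\mathbb{F}}_p}
\newcommand{\bZp}{\bar{\mathbb{Z}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
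\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\hi}{top}
\DeclareMathOperator{\lo}{bot}

\begin{document}
\title{Coadjoint orbits and the existence of crystalline lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a $p$-adic field $F$ and a split connected reductive group $G$
whose Coxeter number is less than $p$.
We prove that every continuous representation $\Gal_F\to G(\bFp)$
has a crystalline lift.
Lin showed this for $G=\mathrm F_4$, with the help of a computer,
and for $G$ with connected center when $[F:\Q_p]>\frac12\dim G$.

Our proof is the same for all $G$ and $F$, so it also covers
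$\mathrm E_6$, $\mathrm E_7$ and $\mathrm E_8$ over fields of small degree.
It uses no moduli stacks, $(\varphi,\Gamma)$-modules or machine computation.
The main step is an inequality for families of coadjoint orbits of a Borel
subgroup, which we deduce from the finiteness of the number of nilpotent orbits.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Throughout, $F$ is a finite extension of $\Q_p$, and $G$ is a split connected
reductive group, with its Chevalley model over $\Z$.
We always assume $p>h_G$, where $h_G$ is the largest Coxeter number of a
simple factor of $G$ (and $h_G=1$ for a torus).
Galois representations are continuous. A $G$-valued representation is
{\it crystalline} if its composite with one, equivalently every, faithful
algebraic representation of $G$ is crystalline.

\begin{thm}[Theorem \ref{thm:lift}]
\label{thm:main}
Every $\bar\rho:\Gal_F\to G(\bFp)$ has a crystalline lift
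$\rho:\Gal_F\to G(\bZp)$.
If $\bar\rho$ takes values in a standard parabolic subgroup, then $\rho$
can be chosen with values in the same subgroup.
\end{thm}

This contains the main theorem of Lin \cite[Theorem 1.1]{Lin26}, which
is the first assertion under the additional hypotheses that $G$ has
connected center and that either $G=\mathrm F_4$ or
$[F:\Q_p]>\frac12\dim G$.
The lift can also be made Hodge--Tate regular (Remark \ref{rem:regular}).

We find the lift on a single deformation ring.

\begin{thm}[Theorem \ref{thm:flat}]
\label{thm:intro-flat}
Let $P=U\rtimes L$ be minimal among the parabolic subgroups containing the
image of $\bar\rho$, and let $Z$ be the maximal central torus of $L$.
Let $\tau$ be a lift of the Levi part of $\bar\rho$ to the ring of integers
$\cO$ of a $p$-adic field.
The ring that parametrizes $P$-valued lifts of $\bar\rho$ whose Levi part is a
$Z$-valued unramified twist of $\tau$ is a complete intersection,
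flat over $\cO$ of relative dimension $\dim Z+([F:\Q_p]+1)\dim U$.
\end{thm}

Behind this is a statement in Lie theory. Its simplest case reads as follows.

\begin{thm}[Theorem \ref{thm:orbits}]
\label{thm:intro-orbits}
Let $B\subset G_{\bFp}$ be a Borel subgroup, with Lie algebra $\fb$, and let
$\fn$ be the Lie algebra of its unipotent radical.
If $Y\subset\fn^*$ is an irreducible $B$-stable closed subvariety, then a
general $\xi\in Y$ satisfies
\[
\dim Y\le\dim\fb\xi+\dim\fn\xi .
\]
\end{thm}

\subsection{Past works}

\subsubsection{Crystalline lifts}
Muller \cite{Mu13} treated $\GL_2$ and $\GL_3$ by varying the unramified
twists of the diagonal blocks. The same twists are the parameters in
Theorem \ref{thm:intro-flat}.
Emerton and Gee \cite{EG23} settled $\GL_n$, for all $p$, using their stack
of \'etale $(\varphi,\Gamma)$-modules.
Lin lifted irreducible representations valued in any reductive group
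\cite{Lin22}, and went on to study $\mathrm G_2$ \cite{Lin20} and the
classical groups \cite{Lin23,Lin25}.
Lemmas \ref{lem:levi} and \ref{lem:levi-lift} below are in substance results
of \cite{Lin22}. We include proofs, which are short when $p>h_G$.

The closest work is \cite{Lin26}. It finds equations for Borel and twisted
Borel versions of the reduced Emerton--Gee stack, stratifies these stacks,
and bounds each stratum by a quadratic ``cone model''. It then matches
irreducible components with those of potentially semistable and crystalline
stacks. For $\mathrm F_4$ the strata are enumerated by computer, and when
$F=\Q_p$ four extra components need a further deformation argument.
We keep from \cite{Lin26} the idea that only the quadratic terms of the
equations matter.

\subsubsection{Flatness of deformation rings}
A deformation ring is flat as soon as its special fiber has the dimension
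predicted by Mazur's obstruction theory \cite{Maz89}.
This is how B\"ockle--Iyengar--Pa\v sk\=unas \cite{BIP23} and
Pa\v sk\=unas--Quast \cite{PQ24} treat unrestricted deformation rings. They
obtain lifts to characteristic zero, with no condition from $p$-adic Hodge
theory. Thorne \cite[\S3.3.2]{Th15} used dimension counts for upper
triangular lifts of the trivial representation when $[F:\Q_p]$ is large.
We follow the same pattern, but use none of these results.

\subsubsection{Other sources}
The relation between tangent cones of representation spaces and cup products
is familiar from Goldman--Millson \cite{GM88}.
The normal form in Step 1 of the proof of Theorem \ref{thm:orbits} is the
usual cross-section for a unipotent group action. For coadjoint orbits of
maximal unipotent subgroups, compare the minimal representatives of
Goodwin--Mosch--R\"ohrle \cite{GMR16}.
Our use of nilpotent orbits is modeled on the classical proof that
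$\dim\fg_1\le\dim\fg_0$ in a $\Z$-graded reductive Lie algebra, which rests
on Richardson's finiteness theorem \cite{Ric67}.

\subsection{The strategy}

Choose $\tau$ crystalline, with very large Hodge--Tate weights on
$\fu=\operatorname{Lie}U$. Then every lift as in Theorem
\ref{thm:intro-flat} is crystalline. So it is enough to bound the dimension
of the special fiber of the deformation ring.

Conjugation by a central cocharacter of $L$ contracts $\bar\rho$ to its Levi
part, and the dimension can only go up in the limit.
At the limit point, the tangent cone lies in the zero locus of a quadratic
map $Q$ with values in $H^2(\Gal_F,\fu)$, given by cup products.

By Tate duality, a linear form on $H^2(\Gal_F,\fu)$ is an element
$\xi\in\fu^*$. The rank of the corresponding quadratic form $Q_\xi$ is
bounded below in terms of the coadjoint orbit of $\xi$.
Theorem \ref{thm:orbits} says that small orbits only occur in small
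families, and it yields $\dim\{\xi:\rk Q_\xi\le j\}\le j/2$.
A count with Gauss sums then shows that $Q^{-1}(0)$ has the expected
dimension.

\subsection{Final thoughts}

It is suggested in \cite[\S1.1.1]{Lin26} that general points of the four
extra components for $\mathrm F_4$ may have no Borel-valued lift.
Theorem \ref{thm:main} shows that they do have one, which is why these
components need no separate treatment here.
We do not reprove the results of \cite{Lin26} that enumerate the irreducible
components of Emerton--Gee stacks.

{\bf Part I} bounds the dimension of $Q^{-1}(0)$, and
{\bf Part II} constructs the lifts.

\bigskip
\phantomsection
\addcontentsline{toc}{part}{Part I: The mod $p$ cone}
\noindent{\large Part I: The mod $p$ cone}

\section{Minimal parabolics}

\begin{notation}
Put $k=\bFp$, $d=[F:\Q_p]$ and $\Gamma=\Gal_F$.
Let $\omega$ be the mod $p$ cyclotomic character.
Fix an arithmetic Frobenius $\Frob\in\Gamma$, and an element $\sigma$ of the
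inertia group that lifts a topological generator of tame inertia.
We write $H^i(-)$ for $H^i(\Gamma,-)$ and $h^i(-)$ for its dimension.
Local Tate duality and the local Euler characteristic formula are used freely.

Lie algebras are denoted by gothic letters, and are taken over $k$ in Part I.
If $\xi$ is a vector in a representation of a Lie algebra and $\fa$ is a
subspace of that algebra, then $\fa\xi$ and $\fa_\xi$ denote the image and
the kernel of the map $x\mapsto x\xi$ on $\fa$.
\end{notation}

The hypothesis $p>h_G$ enters through three standard facts.

\begin{itemize}
\item[(H1)] The order of the Weyl group is prime to $p$.
Root vectors satisfy $[e_\alpha,e_\beta]\ne0$ in $\fg$ whenever
$\alpha+\beta$ is a root.

\item[(H2)] If $P$ is a parabolic subgroup with unipotent radical $U$, there
is a $P$-equivariant isomorphism $\exp:\fu\to U_k$ of algebraic groups, where
$\fu$ has the Baker--Campbell--Hausdorff group law \cite[\S5]{Sei00}.
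In particular $U_k$ is killed by $p$, and $\Ad(\exp x)=\exp(\ad x)$ on $\fu$.

\item[(H3)] The prime $p$ is very good for $G$. Hence $\fg$ has a
nondegenerate $G$-invariant bilinear form, there are finitely many nilpotent
orbits in $\fg$, and the orbit of $x\in\fg$ has tangent space $[\fg,x]$
at $x$ (\cite{Ric67}, \cite[\S2]{Jan04}).
\end{itemize}

\begin{setup}
\label{setup}
Fix $\bar\rho:\Gamma\to G(k)$, and let $P$ be minimal among the parabolic
subgroups containing its image. Elements of $G(k)$ lift to $G(\bZp)$, so we
may conjugate $\bar\rho$ and assume that $P=U\rtimes L$ is standard.
Let $\pi:P\to L$ be the projection and $Z$ the maximal central torus of $L$.
Fix a cocharacter $\lambda$ of $Z$ whose weights on $\fu$ are positive.
Put $\bar\tau=\pi\circ\bar\rho$. By minimality, no proper parabolic subgroup
of $L_k$ contains $\bar\tau(\Gamma)$.

Unless stated otherwise, $\Gamma$ acts on $\fg$ through $\Ad\bar\tau$.
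\end{setup}

\begin{lem}[cf.\ \cite{Lin22}]
\label{lem:levi}
The representation $\bar\tau$ is tame. The element $s=\bar\tau(\sigma)$ lies
in a maximal torus $T\subset L_k$ which is normalized by $\bar\tau(\Gamma)$,
and $\fl^s=\ft$. The order of $\bar\tau(\Gamma)$ is prime to $p$, and
$\fl^\Gamma=\fz$.
\end{lem}

\begin{proof}
By Borel--Tits \cite[\S3]{BT71}, the normalizer of a nontrivial closed
unipotent subgroup of $L_k$ lies in a proper parabolic subgroup. So
$\bar\tau(\Gamma)$ normalizes no such subgroup. In particular the image of
wild inertia is trivial. Thus $s$ is semisimple, and $\bar\tau(\Gamma)$ is
generated by $s$ and by $f=\bar\tau(\Frob)$, which normalizes
$\langle s\rangle$.

The connected centralizer $T$ of $s$ in $L_k$ is reductive of maximal rank,
contains $s$, has Lie algebra $\fl^s$, and is normalized by $f$.
Every automorphism of a linear algebraic group preserves some Borel subgroup
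\cite[Theorem 7.2]{St68}, so $f$ normalizes a Borel subgroup of $T$.
Its unipotent radical is normalized by $s$ and $f$, and is therefore trivial.
Hence $T$ is a maximal torus.

As $T(k)$ has no $p$-torsion, (H1) shows that $\bar\tau(\Gamma)$ has order
prime to $p$. It follows that $\fl^\Gamma=\ft^\Gamma=X_*(T)^\Gamma\otimes k$.
If $\mu\in X_*(T)^\Gamma$, then the Levi subgroup $Z_L(\mu)$ contains
$\bar\tau(\Gamma)$, so it equals $L$. Hence $X_*(T)^\Gamma=X_*(Z)$.
\end{proof}

After conjugating by $L(k)$, we take $T$ to be the standard split torus.
The group $P$ acts on $\fu^*$, and $\fp$ acts by $(x\xi)(y)=-\xi([x,y])$. Put
\[
E=\Hom_\Gamma(\fu,k(1))\subset\fu^*.
\]
Tate duality identifies $E$ with $H^2(\fu)^*$.
By Lemma \ref{lem:levi}, the $\Gamma$-modules $\fp$ and $\fu^*(1)$ are
semisimple. For $\xi\in E$, the map $x\mapsto x\xi$ from the first to the
second is $\Gamma$-equivariant. Taking invariants gives
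\begin{equation}
\label{eq:inv}
\fp\xi\cap E=\fp^\Gamma\xi,\qquad \fu\xi\cap E=\fu^\Gamma\xi .
\end{equation}

\section{Families of coadjoint orbits}

Put $\zeta=\omega(\sigma)$ and
\[
\fn=\fu^s,\qquad \fb=\ft\oplus\fn,\qquad B=T\exp(\fn),\qquad
V=\{\xi\in\fu^*:\xi\circ\Ad(s)=\zeta\xi\}.
\]
Then $E\subset V$. The connected group $B\subset P$ commutes with $s$, so it
acts on $V$. Since $\fl^s=\ft$, we have $\fg^s=\fn^-\oplus\fb$, where $\fn^-$
is spanned by the $e_{-\gamma}$ with $e_\gamma\in\fn$.

The next theorem holds for any $\zeta\in k^\times$ and any $s\in T(k)$ with
$\fl^s=\ft$, as its proof does not involve $\Gamma$.
Theorem \ref{thm:intro-orbits} is the case $L=T$, $s=1$, $\zeta=1$.

\begin{thm}
\label{thm:orbits}
Let $Y\subset V$ be an irreducible $B$-stable closed subvariety.
There is a smooth $B$-stable dense open subset $Y^\circ\subset Y$ such that
\[
\dim Y\le\dim\fb\xi+\dim\fn\xi\qquad\text{for all }\xi\in Y^\circ .
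\]
\end{thm}

\subsection{Leading roots}
Let $\Phi_U$ be the set of roots of $T$ in $\fu$. Fix a total order on
$X^*(T)$, compatible with addition, in which these roots are positive.
For example, take a lexicographic order whose first coordinate is $\lambda$.

\begin{defn}
For $0\ne\eta\in\fu^*$, let $\hi(\eta)$ be the largest $\beta\in\Phi_U$ with
$\eta(e_\beta)\ne0$. For $0\ne x\in\fn$, let $\lo(x)$ be the smallest root
$\gamma$ such that $e_\gamma$ occurs in $x$.
For a subspace $A$, let $\hi(A)$ or $\lo(A)$ be the set of values taken on
$A\smallsetminus\{0\}$.
For $S\subset\Phi_U$, define $\pr_S:\fu^*\to k^S$ by
$\eta\mapsto(\eta(e_\beta))_{\beta\in S}$.
\end{defn}

By row reduction, the set $\hi(A)$ or $\lo(A)$ has $\dim A$ elements, and for
$A\subset\fu^*$ the map $\pr_{\hi(A)}$ restricts to an isomorphism on $A$.
The action of $B$ on $\fu^*$ preserves $\hi$, and the action of $\fn$
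strictly lowers it. Moreover, for nonzero $x\in\fn$ and $\eta\in\fu^*$,
\begin{equation}
\label{eq:lead}
\alpha:=\hi(\eta)-\lo(x)\in\Phi_U\quad\Longrightarrow\quad
x\eta\ne0\ \text{ and }\ \hi(x\eta)=\alpha .
\end{equation}
Indeed, if $\alpha'>\alpha$, then $[x,e_{\alpha'}]$ only involves roots
larger than $\hi(\eta)$. On the other hand, the smallest root in
$[x,e_\alpha]$ is exactly $\hi(\eta)$, by (H1).

\subsection{Proof of Theorem \ref{thm:orbits}}
For $\alpha\in\Phi_U$, let $\fu_{\ge\alpha}$ be the span of the
$e_\beta\in\fu$ with $\beta\ge\alpha$. This is a $B$-stable subspace.
Let $Y^\circ$ be the set of smooth points $\xi$ of $Y$ at which $\dim\fb\xi$
and the ranks of all the maps
\[
\fn\to(\fu_{\ge\alpha})^*,\qquad x\mapsto (x\xi)|_{\fu_{\ge\alpha}},
\]
take their largest values on $Y$. It is open, dense and $B$-stable.
These ranks determine the set $J=\hi(\fn\xi)$, which is thus the same for all
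$\xi\in Y^\circ$. Both sides of the desired inequality are constant on
$Y^\circ$, so it suffices to prove it at one point.

\medskip\noindent
{\bf Step 1: a cross-section.}
For $\xi\in Y^\circ$, the subspace $\fn\xi\subset T_\xi Y$ maps
isomorphically to $k^J$. So $\pr_J:Y^\circ\to k^J$ is smooth. Its fiber
$\Sigma$ over $0$ is smooth, and
\[
T_\xi Y=\fn\xi\oplus T_\xi\Sigma\qquad(\xi\in\Sigma).
\]
To see that $\Sigma$ is nonempty, take $\xi\in Y^\circ\smallsetminus\Sigma$,
and let $\alpha$ be the largest element of $J$ with $\xi(e_\alpha)\ne0$.
Choose $x\in\fn$ with $\hi(x\xi)=\alpha$ and
$(x\xi)(e_\alpha)=-\xi(e_\alpha)$. Then
\[
\exp(x)\xi=\xi+x\xi+\tfrac12x(x\xi)+\cdots
\]
vanishes on $e_\alpha$, and agrees with $\xi$ on $e_\beta$ for
$\beta>\alpha$. After finitely many such moves we reach $\Sigma$.

\medskip\noindent
{\bf Step 2: nilpotent orbits.}
Extend each $\xi\in\fu^*$ to $\tilde\xi\in\fg^*$ by zero on the opposite
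parabolic subalgebra $\fl\oplus\fu^-$. The invariant form identifies
$\tilde\xi$ with an element of $\fu^-$, which is nilpotent.
There are finitely many nilpotent orbits, so $\xi\mapsto\tilde\xi$ sends some
nonempty open subset of $\Sigma$ into a single $G$-orbit.
Fix $\xi$ in this open subset, and define
\[
\theta:\fg\to\fu^*,\qquad \theta(x)(y)=-\tilde\xi([x,y]).
\]
The orbit has tangent space $\fg\tilde\xi$ by (H3), so
$T_\xi\Sigma\subset\theta(\fg)$. Also $\theta(x)=x\xi$ for $x\in\fb$.
Hence $T_\xi Y\subset\theta(\fg)\cap V$.
Now $\theta$ maps $\fg^s$ into $V$, and maps the other eigenspaces of $s$ in
$\fg$ into the other eigenspaces of $s$ in $\fu^*$.
Therefore $T_\xi Y\subset\theta(\fg^s)$.
Put $S=\hi(T_\xi Y)$, so that $\#S=\dim Y$. We have shown that
\[
\pr_S\circ\,\theta:\fg^s=\fn^-\oplus\fb\longrightarrow k^S
\quad\text{is surjective.}
\]

\medskip\noindent
{\bf Step 3: the kernel.}
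The kernel of this map contains $\fb_\xi$. We claim that it also contains
$e_{-\gamma}$ for every $\gamma\in\lo(\fn_\xi)$.

Suppose not. Then $\tilde\xi([e_{-\gamma},e_\beta])\ne0$ for some
$\beta\in S$. This means that $\alpha=\beta-\gamma$ lies in $\Phi_U$ and that
$\xi(e_\alpha)\ne0$. Choose $x\in\fn_\xi$ with $\lo(x)=\gamma$, and
$\eta\in T_\xi Y$ with $\hi(\eta)=\beta$.
The spaces $\fn_{\xi'}$ for $\xi'\in Y^\circ$ are the kernels of a family of
linear maps of constant rank, so they form a vector bundle. Extend $x$ to a
local section $x(\xi')$ of this bundle. Differentiating the identity
$x(\xi')\xi'=0$ at $\xi$ in the direction $\eta$ gives $x\eta\in\fn\xi$.
By \eqref{eq:lead}, we get $\alpha=\hi(x\eta)\in J$.
As $\xi\in\Sigma$, this forces $\xi(e_\alpha)=0$, a contradiction.

So the kernel has dimension at least $\dim\fb_\xi+\dim\fn_\xi$, and
\[
\dim Y\le(\dim\fb-\dim\fb_\xi)+(\dim\fn^--\dim\fn_\xi)
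=\dim\fb\xi+\dim\fn\xi .
\]
This proves the theorem. \qed

\subsection{Galois invariants}

\begin{cor}
\label{cor:orbits}
Every irreducible closed subvariety $Y_0\subset E$ contains a point $\xi$ with
$\dim Y_0\le\dim\fp^\Gamma\xi+\dim\fn\xi$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:orbits} to the closure $Y$ of $BY_0$.
The open set $Y^\circ$ meets $BY_0$ and is $B$-stable, so it contains a point
$\xi\in Y_0$. Consider the map $T_\xi Y_0\to T_\xi Y/\fb\xi$. Its target has
dimension at most $\dim\fn\xi$. Its kernel lies in
$\fp\xi\cap E$, which is $\fp^\Gamma\xi$ by \eqref{eq:inv}.
\end{proof}

\section{The cup product cone}

In this section we assume $U\neq1$, so that $p$ is odd.

\begin{defn}
Let $\nu:\Gamma\to\F_p$ be the unramified homomorphism with $\nu(\Frob)=1$.
Define a quadratic map
\[
Q:\fz\oplus H^1(\fu)\to H^2(\fu),\qquad
Q(z,c)=\nu\cup[z,c]+\tfrac12[c\cup c].
\]
Here $[c\cup c']$ is the class of $(g,g')\mapsto[c(g),gc'(g')]$, which is
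symmetric in the classes $c$ and $c'$. For $\xi\in E$, let $Q_\xi$ be the
quadratic form obtained by composing $Q$ with
$H^2(\xi):H^2(\fu)\to H^2(k(1))=k$.
\end{defn}

\begin{lem}
\label{lem:rank}
For every $\xi\in E$,
\[
\rk Q_\xi\ \ge\ 2\dim\fp^\Gamma\xi+d\dim\fu\xi
\ \ge\ 2(\dim\fp^\Gamma\xi+\dim\fn\xi).
\]
\end{lem}

\begin{proof}
The alternating pairing $\xi([\,\cdot,\cdot\,]):\fu\times\fu\to k(1)$ is
$\Gamma$-equivariant. Its radical is $\fu_\xi$, and the annihilator of
$\fu_\xi$ in $\fu^*$ is $\fu\xi$. Choose a $\Gamma$-stable complement $\fu'$
to $\fu_\xi$ in $\fu$. On $\fz\oplus H^1(\fu')\oplus H^1(\fu_\xi)$, the
bilinear form attached to $Q_\xi$ has a matrix of the shape
\[
\begin{pmatrix}0&*&A\\ *&D&0\\ A^{t}&0&0\end{pmatrix},
\qquad\text{so}\qquad \rk Q_\xi\ge\rk D+2\rk A .
\]

The pairing identifies $\fu'$ with $\fu'^*(1)$. By Tate duality, $D$ is
nondegenerate and $h^2(\fu')=h^0(\fu')=\dim\fu^\Gamma\xi$. The Euler
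characteristic formula gives
\[
\rk D=h^1(\fu')=d\dim\fu\xi+2\dim\fu^\Gamma\xi .
\]

For $z\in\fz$, the restriction $v=(z\xi)|_{\fu_\xi}$ is a $\Gamma$-invariant
vector of $(\fu_\xi)^*(1)$. Up to sign, $A(z,\cdot)$ is the Tate pairing with
the class $\nu v\in H^1((\fu_\xi)^*(1))$. If $v\ne0$, then $kv$ is a direct
summand of the semisimple module $(\fu_\xi)^*(1)$, so this class is nonzero.
Hence $A(z,\cdot)=0$ exactly when $z\xi\in\fu\xi$. By \eqref{eq:inv}, this is
the same as $z\xi\in\fu^\Gamma\xi$. Since $\fp^\Gamma=\fz\oplus\fu^\Gamma$ by
Lemma \ref{lem:levi}, we get
\[
\rk A=\dim\fp^\Gamma\xi-\dim\fu^\Gamma\xi .
\]
The first inequality follows.

The second is clear if $d\ge2$. If $d=1$, then $F=\Q_p$ and $\zeta\ne1$, so
$\xi$ vanishes on the subalgebra $\fn=\fu^s$. The image of $\fn$ in the
symplectic space $\fu/\fu_\xi$ is then isotropic, which gives
$2\dim\fn\xi\le\dim\fu\xi$.
\end{proof}

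\begin{thm}
\label{thm:cone}
We have $\dim Q^{-1}(0)\le\dim Z+h^1(\fu)-h^2(\fu)$.
\end{thm}

\begin{proof}
For $j\ge0$, let $E_j\subset E$ be the closed subset where $\rk Q_\xi\le j$.
Applying Corollary \ref{cor:orbits} and Lemma \ref{lem:rank} to its
irreducible components, we find
\[
\dim E_j\le j/2 .
\]

Put $a=\dim Z+h^1(\fu)$ and $b=h^2(\fu)$. After a choice of bases, $Q$ is a
map $k^a\to k^b$ defined over a finite field, and $E=k^b$.
Let $\F_t$ run over the finite extensions of that field, and let $\psi$ be a
nontrivial additive character of $\F_t$. Diagonalizing a quadratic form of
rank $j$ on $\F_t^a$ shows that its Gauss sum has absolute value $t^{a-j/2}$.
Therefore
\[
\#Q^{-1}(0)(\F_t)
=t^{-b}\sum_{\xi\in\F_t^b}\ \sum_{x\in\F_t^a}\psi(Q_\xi(x))
\le t^{a-b}\sum_{j=0}^a t^{-j/2}\,\#E_j(\F_t)=O(t^{a-b}).
\]
A geometrically irreducible variety of dimension $e$ has $(1+o(1))t^e$ points
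over $\F_t$ \cite{LW54}. So $\dim Q^{-1}(0)\le a-b$.
\end{proof}

\section{Examples: $\PGL_3$ and $\mathrm F_4$}

These examples are not used later. In both, $F=\Q_p$ and $P$ is a Borel
subgroup.

\begin{example}
Let $G=\PGL_3$, with highest root $\gamma$. Suppose that $\Gamma$ acts on the
two simple root spaces by nontrivial characters with product $\omega$.
Then $h^1(\fu)=4$ and $h^2(\fu)=1$. In suitable coordinates
$x_1,\dots,x_4$ on $H^1(\fu)$,
\[
Q=x_1x_2+\gamma(z)x_3 .
\]
This is the quadratic part of the equation found in \cite[\S5]{Lin26}.
For $\xi\ne0$ we have $\dim\fp^\Gamma\xi=1$ and $\dim\fu\xi=2$, so the first
inequality of Lemma \ref{lem:rank} is an equality.
\end{example}

\begin{example}
Let $G=\mathrm F_4$ and $\bar\tau=\mu\circ\omega$, where $\mu$ is the second
fundamental coweight. There are $4$ positive roots of $\mu$-degree $0$ and
$12$ of degree $1$. They form Configuration IV of \cite[\S8]{Lin26}, which
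gives one of the extra components. Here $\dim E=12$, $\dim\fp^\Gamma=8$ and
$\dim\fn=4$. So Corollary \ref{cor:orbits} is an equality for $Y_0=E$.
\end{example}

\bigskip
\phantomsection
\addcontentsline{toc}{part}{Part II: The $p$-adic lifts}
\noindent{\large Part II: The $p$-adic lifts}

\section{Parabolic deformation rings}

We keep Setup \ref{setup}. Let $\cO\subset\bZp$ be the ring of integers of a
finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$,
such that $\bar\rho$ takes values in $P(\F)$.
Let $\tau:\Gamma\to L(\cO)$ be any lift of $\bar\tau$.
In this section Lie algebras are taken over $\F$.
The results are unaffected by enlarging $\cO$, so we may assume that the map
$\exp$ of (H2) is defined over $\F$.

\begin{defn}
Put $r=\dim Z$. Let $\Lambda\cong\cO[\![z_1,\dots,z_r]\!]$ be the completed
local ring of $Z_\cO$ at the identity of its special fiber.
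For a $\Lambda$-algebra $A$, let $\tau_A:\Gamma\to L(A)$ be the product of
$\tau$ with the unramified character that sends $\Frob$ to the tautological
point of $Z(\Lambda)$.

Let $R(\bar\rho)$ be the complete local Noetherian $\Lambda$-algebra that
pro-represents
\[
A\longmapsto\{\rho:\Gamma\to P(A)\ \text{lifting }\bar\rho,\
\text{with }\pi\circ\rho=\tau_A\}
\]
on Artinian local $\Lambda$-algebras with residue field $\F$.
Put $\bar R(\bar\rho)=R(\bar\rho)/\varpi$.
Regarding $\bar\tau$ as a $P$-valued representation, we define
$R(\bar\tau)$ and $\bar R(\bar\tau)$ in the same way.
\end{defn}

These framed deformation rings exist for the usual reason \cite{Maz89}:
the maximal pro-$p$ quotient of every open subgroup of $\Gamma$ is finitely
generated.

\subsection{The number of equations}

\begin{lem}
\label{lem:presentation}
We have $R(\bar\rho)\cong\Lambda[\![x_1,\dots,x_n]\!]/(f_1,\dots,f_m)$ with
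$n-m=(d+1)\dim U$.
\end{lem}

\begin{proof}
This is Mazur's argument. Let $\fu(\bar\rho)$ denote $\fu$ with the action
$\Ad\bar\rho$. The tangent space of $R(\bar\rho)$ relative to $\Lambda$ is
the space of cocycles $Z^1(\fu(\bar\rho))$. Let $n$ be its dimension, and
write $R(\bar\rho)=S/I$ with $S=\Lambda[\![x_1,\dots,x_n]\!]$.

Since $\pi$ is smooth with kernel $U$, the obstruction to lifting the
universal representation to $S/\fm_SI$, with its Levi part prescribed, is a
class in $H^2(\fu(\bar\rho))\otimes I/\fm_SI$.
Suppose that a nonzero linear form on $I/\fm_SI$ kills this class.
Then the corresponding extension $S'$ of $R(\bar\rho)$ by $\F$ splits as an
extension of $\Lambda$-algebras. Its relative tangent space then has
dimension $n+1$, which is impossible for a quotient of $S$.
So $I$ is generated by $m=h^2(\fu(\bar\rho))$ elements.
Finally $n=\dim U+h^1(\fu(\bar\rho))-h^0(\fu(\bar\rho))$, and the Euler
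characteristic formula gives the value of $n-m$.
\end{proof}

\subsection{The special fiber}

\begin{lem}
\label{lem:contract}
We have $\dim\bar R(\bar\rho)\le\dim\bar R(\bar\tau)$.
\end{lem}

\begin{proof}
We compare Hilbert--Samuel functions. Fix $j\ge1$, and consider the finite
ring $\Lambda_j=\Lambda/(\varpi,\fm_\Lambda^j)$. For any
$\Lambda_j$-algebra $A$, let $X(A)$ be the set of homomorphisms
$\rho:\Gamma\to P(A)$ with open kernel such that $\pi\circ\rho=\tau_A$.
Such a $\rho$ maps the open subgroup $\ker\tau_{\Lambda_j}$ into $U(A)$,
which is killed by $p$ and is nilpotent of class less than $h_G$.
The maximal pro-$p$ quotient of $\ker\tau_{\Lambda_j}$ is finitely generated,
so all these $\rho$ factor through one finite quotient of $\Gamma$.
Hence $X$ is an affine scheme of finite type over $\F$. Its completed local
rings at $\bar\rho$ and $\bar\tau$ are
$R(\bar\rho)\otimes_\Lambda\Lambda_j$ and
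$R(\bar\tau)\otimes_\Lambda\Lambda_j$.

The function $x\mapsto\dim_k\cO_{X_k,x}/\fm_x^j$ on $X(k)$ is upper
semicontinuous, because it is the fiber dimension of the coherent sheaf of
principal parts of order $j-1$. As $\lambda$ is central in $L$, conjugation
by $\lambda$ defines an action of $\mathbb G_m$ on $X$, and our function is
constant on its orbits. Moreover
$\lim_{t\to0}\lambda(t)\bar\rho\lambda(t)^{-1}=\bar\tau$. Therefore
\[
\dim_\F\bar R(\bar\rho)/\fm^j\le\dim_\F\bar R(\bar\tau)/\fm^j,
\]
where $\fm$ denotes the maximal ideal on each side. This holds for all $j$,
and the lemma follows.
\end{proof}

\begin{lem}
\label{lem:tangent-cone}
We have $\dim\bar R(\bar\tau)\le r+(d+1)\dim U$.
\end{lem}

\begin{proof}
If $U=1$, then $R(\bar\tau)=\Lambda$. So assume $U\ne1$.
Let $\fm$ be the maximal ideal of $\bar R(\bar\tau)$, and put
$A=\bar R(\bar\tau)/\fm^3$. Write the universal lift over $A$ as
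$g\mapsto\exp(c(g))\tau_A(g)$, with $c(g)\in\fu\otimes\fm/\fm^3$.
Let $z\in\fz\otimes\fm/\fm^2$ be the class of the tautological point of
$Z(A)$. The pair $(z,c\bmod\fm^2)$ identifies the tangent space
$(\fm/\fm^2)^*$ with $\fz\oplus Z^1(\fu)$.

On $\fu\otimes\fm/\fm^3$, the element $\tau_A(g)$ acts by
$y\mapsto gy+\nu(g)[z,gy]$. By the Baker--Campbell--Hausdorff formula, the
universal lift being a homomorphism means that
\[
c(gg')-c(g)-gc(g')=\nu(g)[z,gc(g')]+\tfrac12[c(g),gc(g')].
\]
The right side is a $2$-cocycle with values in $\fu\otimes\fm^2/\fm^3$.
Its class is the image of $Q$ under
\[
H^2(\fu)\otimes\Sym^2(\fm/\fm^2)\longrightarrow H^2(\fu)\otimes\fm^2/\fm^3,
\]
where we regard $Q$ as a quadratic map on $\fz\oplus Z^1(\fu)$.
The left side shows that this class vanishes in $H^2(\fu)\otimes\fm/\fm^3$,
and hence in the subspace $H^2(\fu)\otimes\fm^2/\fm^3$.
So the coordinates of $Q$ vanish in the associated graded ring of
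$\bar R(\bar\tau)$. In other words, the tangent cone lies in the zero locus
of $Q$ in $\fz\oplus Z^1(\fu)$.
A Noetherian local ring has the same dimension as its tangent cone, so
Theorem \ref{thm:cone} gives
\[
\dim\bar R(\bar\tau)\le r+\dim Z^1(\fu)-h^2(\fu)=r+(d+1)\dim U.\qedhere
\]
\end{proof}

\begin{thm}
\label{thm:flat}
The ring $R(\bar\rho)$ is a complete intersection, flat over $\cO$ of
relative dimension $r+(d+1)\dim U$.
In particular, $\bar\rho$ has a lift $\rho:\Gamma\to P(\cO')$, for some
finite extension $\cO'\subset\bZp$ of $\cO$, such that $\pi\circ\rho$ is a
$Z$-valued unramified twist of $\tau$.
\end{thm}

\begin{proof}
The regular local ring $\Lambda[\![x_1,\dots,x_n]\!]$ of Lemma
\ref{lem:presentation} has dimension $1+r+n$. By Lemmas \ref{lem:contract}
and \ref{lem:tangent-cone}, its quotient by the $m+1$ elements
$f_1,\dots,f_m,\varpi$ has dimension at most $r+n-m$. So these elements form
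a regular sequence, which is the first assertion. It follows that
$R(\bar\rho)[1/p]\ne0$. The residue field at any maximal ideal of this ring
is finite over $\Q_p$, and we obtain a local $\cO$-algebra homomorphism
$R(\bar\rho)\to\cO'$.
\end{proof}

\section{The existence of crystalline lifts}

We normalize Hodge--Tate weights so that the cyclotomic character
$\chi_{\mathrm{cyc}}$ has weight $1$. We need two standard facts.

\begin{itemize}
\item[(C1)] Let $K$ be a $p$-adic field, and regard a character of $\Gal_K$ as
a character of $K^\times$ by class field theory. If its restriction to
$\cO_K^\times$ is a product of integer powers of embeddings
$K\to\bar\Q_p$, then it is crystalline. Indeed, it is an unramified twist of
a product of powers of conjugates of a Lubin--Tate character.

\item[(C2)] Let $M'$ and $M''$ be crystalline representations of $\Gamma$
over $\Q_p$. If every Hodge--Tate weight of $M'$ exceeds every weight of
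$M''$ by at least $2$, then every extension $0\to M'\to M\to M''\to0$ is
crystalline.
\end{itemize}

\noindent
To see (C2), put $X=\Hom(M'',M')$. Its weights are positive, so
$\dim H^1_f(X)=h^0(X)+d\dim X$ by \cite[Corollary 3.8.4]{BK90}.
The representation $X^*(1)$ has no weight $0$, so $h^2(X)=0$.
The Euler characteristic formula now gives $H^1_f(X)=H^1(X)$.

\begin{lem}[cf.\ \cite{Lin22}]
\label{lem:levi-lift}
For $\cO$ large enough, $\bar\tau$ has a crystalline lift
$\tau:\Gamma\to L(\cO)$.
\end{lem}

\begin{proof}
Let $w\in N_L(T)/T$ be the image of $\bar\tau(\Frob)$. Its order $n$ is prime
to $p$. Let $K\subset\bar\Q_p$ be the unramified extension of $F$ of degree
$n$, let $\phi\in\Gal(K/F)$ be the arithmetic Frobenius, and let $q$ be the
cardinality of the residue field of $F$.
By Lemma \ref{lem:levi}, $\bar\tau$ maps $\Gal_K$ into $T(k)$. Class field
theory turns this restriction into a character
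$\bar\chi:K^\times\to T(k)$ with $\bar\chi\circ\phi=w\circ\bar\chi$.

On $\cO_K^\times$ we can write $\bar\chi(x)=\mu(\bar x)$ with
$\mu\in X_*(T)$. The equivariance says that $(q-w)\mu=(q^n-1)\eta$ for some
$\eta\in X_*(T)$. Since $q-w$ is injective on $X_*(T)$ and $w^n=1$, it follows
that $\mu=\sum_{i=0}^{n-1}q^iw^{-1-i}\eta$.
Define $\chi:K^\times\to T(\cO)$ by
\[
\chi(x)=\prod_{i=0}^{n-1}(w^{-1-i}\eta)(\phi^ix)\qquad(x\in\cO_K^\times),
\]
and by sending a fixed uniformizer $\varpi_F$ of $F$ to the Teichm\"uller
lift of $\bar\chi(\varpi_F)$. Then $\chi$ lifts $\bar\chi$ and satisfies
$\chi\circ\phi=w\circ\chi$. By (C1), it defines a crystalline homomorphism
$\Gal_K\to T(\cO)$.

It remains to extend $\chi$ to $\Gamma$. The group scheme $N_L(T)$ is smooth
and $\bar\tau(\Gamma)$ has order prime to $p$. So $\bar\tau$ has a lift
$\tau_0:\Gamma\to N_L(T)(\cO)$ with finite image, and
$\tau_0(\Gal_K)\subset T(\cO)$.
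Let $T_1$ be the pro-$p$ group $\ker(T(\cO)\to T(\F))$, on which
$\Gamma$ acts through $\Gal(K/F)\cong\langle w\rangle$.
Then $\chi\tau_0^{-1}$ lies in $\Hom(\Gal_K,T_1)^{\Gal(K/F)}$.
As $p\nmid n$, the inflation--restriction sequence shows that it extends to a
cocycle $c:\Gamma\to T_1$. The homomorphism $\tau=c\tau_0$ lifts $\bar\tau$
and restricts to $\chi$ on $\Gal_K$. It is crystalline because $K/F$ is
unramified.
\end{proof}

\begin{thm}
\label{thm:lift}
Let $P_0\subset G$ be a standard parabolic subgroup, possibly $G$ itself.
Every $\bar\rho:\Gamma\to P_0(k)$ has a crystalline lift
$\rho:\Gamma\to P_0(\bZp)$.
\end{thm}

\begin{proof}
In Setup \ref{setup}, choose $P$ inside $P_0$. The conjugations that make $P$
and $T$ standard can be carried out in $P_0(k)$, and they lift to
$P_0(\bZp)$. So it suffices to find a crystalline lift with values in $P$.

Fix a faithful representation $M$ of $G$ over $\Q_p$, and decompose it as
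$M=\bigoplus_i M_i$ according to the weights of $\lambda$. The subspaces
$M_{\ge i}=\bigoplus_{j\ge i}M_j$ are stable under $P$, and $P$ acts on
$M_{\ge i}/M_{\ge i+1}=M_i$ through $L$.

Take $\tau$ from Lemma \ref{lem:levi-lift}, and multiply it by
$\lambda\circ\chi_{\mathrm{cyc}}^{(p-1)N}$. It remains a crystalline lift of
$\bar\tau$, and its Hodge--Tate weights on $M_i$ are shifted by $(p-1)Ni$.
For $N$ large, every weight on $M_j$ exceeds every weight on $M_i$ by at
least $2$ whenever $j>i$.

Apply Theorem \ref{thm:flat} to this $\tau$ to obtain a lift
$\rho:\Gamma\to P(\cO')$ of $\bar\rho$. The representations $\pi\circ\rho$
and $\tau$ agree on inertia. So each $M_i\otimes_{\Z_p}\cO'$ is crystalline
under $\pi\circ\rho$, with the same weights as under $\tau$.
By (C2) and descending induction on $i$, each $M_{\ge i}\otimes_{\Z_p}\cO'$
is crystalline under $\rho$. Hence $\rho$ is crystalline.
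\end{proof}

\begin{remark}
\label{rem:regular}
The lift can be chosen with regular Hodge--Tate cocharacters.
In the proof of Lemma \ref{lem:levi-lift}, choose one extension
$\iota:K\to\bar\Q_p$ of each embedding of $F$, and multiply $\chi$ on
$\cO_K^\times$ by
\[
x\longmapsto\prod_\iota\prod_{i=0}^{n-1}(w^{-i}\eta')(\iota\phi^ix),
\qquad \eta'\in(q^n-1)X_*(T).
\]
This factor is equivariant and has trivial reduction. If $\eta'$ is a large
multiple of a regular cocharacter, then all Hodge--Tate cocharacters of
$\tau$ are regular in $L$. For $N$ large, the twist by $\lambda$ makes them
regular in $G$. Finally, $\rho$ has the same Hodge type as $\pi\circ\rho$,
because in every representation of $G$ the latter is the associated graded of
the former.
\end{remark}

\end{document}
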